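\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,mathrsfs,a4wide,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Dir}{\mathrm{Dir}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\title{Uniqueness of regular tangent maps for multiple valued Jacobi fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a multivalued counterpart of Simon's uniqueness theorem, in every dimension and codimension. If one tangent map to a $Q$-valued Jacobi field has only simple, non-degenerate branching away from the origin, then it is the only tangent map. No integrability is assumed, and the tangent map need not be cylindrical. The same conclusion holds for almost minimizers of the Dirichlet energy, and for the coarse blow-ups of an area minimizing current at a flat singular point with power decay. These results follow from a logarithmic epiperimetric inequality for $Q$-valued functions, valid for traces of arbitrary branching type.
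\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $T$ be an $m$-dimensional area minimizing integral current in $\R^{m+k}$. Every sequence of blow-ups of $T$ at an interior point has a subsequence converging to a cone, and it is a basic open problem whether this cone can depend on the sequence. By the work of W. Allard and F. Almgren \cite{AA81} and of L. Simon \cite{Sim83}, it cannot if one tangent cone has multiplicity one and a smooth cross-section. The first paper also requires the Jacobi fields of the cross-section to be integrable. The second replaces this requirement with the \L ojasiewicz inequality.

Near a cone of multiplicity $Q>1$ the linearized problem is multivalued. Over a plane it is the theory of $\Dir$-minimizing $Q$-valued functions of Almgren \cite{Alm00}, revisited by C. De Lellis and E. Spadaro \cite{DLS11}. Over a curved minimal submanifold it is the theory of Jacobi $Q$-fields, which S. Stuvard \cite{Stu17} introduced with a view to extending \cite{AA81} to higher multiplicity. The uniqueness problem reappears at this level: Jacobi $Q$-fields have singular points, and their homogeneous \emph{tangent maps} might depend on the blow-up sequence.

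Tangent maps are unique when $m=2$ \cite{DLS11,Stu17}, and the question for $m\geq3$ is left open in \cite{Stu17}. For $\Dir$-minimizers, B. Krummel and N. Wickramasekera \cite{KW13,KW17} proved uniqueness at $\mathcal H^{m-2}$-almost every singular point and, when $Q=2$, at every point of frequency $1/2$. For area minimizing currents, tangent cones are unique $\mathcal H^{m-2}$-almost everywhere \cite{DLMS23,KW23}, and there are almost everywhere results for the multivalued blow-ups as well \cite{KW26}. All these theorems concern \emph{cylindrical} models, which depend on two variables only. To our knowledge, the literature has no analogue of Simon's theorem for a tangent map which branches along a general cone with smooth cross-section. The aim of this paper is to prove one.

\subsection{Main results}
From now on $m\geq3$ and $\Sf:=\Sf^{m-1}$. Near a submanifold $Z\subset\Sf$ of codimension two we use Fermi coordinates $(z,s)$, where $s\in Z$ and $z=\rho e^{i\theta}$ is a normal vector at $s$. The following condition plays the role of smoothness of the cross-section.

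\begin{definition}[Regular maps]\label{d:reg}
A homogeneous $\Dir$-minimizer $\varphi\colon\R^m\to\A_Q(\R^k)$ of degree $\alpha>0$ is \emph{regular} if there is a smooth closed submanifold $Z\subset\Sf$ of codimension two such that:
\begin{itemize}
\item[$(i)$] $\varphi$ has $Q$ distinct values on $\Sf\setminus Z$ and $Q-1$ distinct values on $Z$;
\item[$(ii)$] the two sheets which meet along $Z$ are $h\pm w$, where $\rho^{-1/2}w$ is a nowhere vanishing smooth function of $(\rho,\theta,s)$, $\theta\in\R$, up to $\rho=0$.
\end{itemize}
\end{definition}

For example, $\pm\sqrt{P}$ is regular for every homogeneous polynomial $P$ on $\C^n$ with $dP\neq0$ away from the origin. So is the set of roots of $y^Q+P_2y^{Q-2}+\dots+P_Q$, with $P_j$ homogeneous of degree $jd$ on $\C^2$, if the discriminant has no repeated factor. These maps are minimizing by \cite{Alm00,Spa10}.

\begin{theorem}[Uniqueness of regular tangent maps]\label{t:jac}
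Let $N$ be a Jacobi $Q$-field on an $m$-dimensional minimal submanifold, in the setting of \cite{Stu17}. Assume that $N$ has zero average, and that it vanishes at $x$ but not in a neighborhood of $x$. If one tangent map to $N$ at $x$ is regular, then it is the unique tangent map to $N$ at $x$.
\end{theorem}

The convergence has a logarithmic rate, and only almost minimality is used: see Theorem \ref{t:almost}. For exact minimizers we also describe the singular set and treat tangent maps at infinity.

\begin{theorem}[$\Dir$-minimizers]\label{t:dir}
Let $u$ be $\Dir$-minimizing.
\begin{itemize}
\item[$(a)$] If $u(0)=Q\llbracket0\rrbracket$ and one tangent map at $0$ is regular, with branch locus $Z$, then it is unique. For small $r$, the set $r^{-1}(\mathrm{sing}(u)\cap\partial B_r)$ is a normal graph over $Z$, whose Lipschitz norm tends to zero with $r$.
\item[$(b)$] If $u$ is defined on $\R^m$, has bounded frequency, and one tangent map at infinity is regular, then the tangent map at infinity is unique.
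\end{itemize}
\end{theorem}

Next, let $T$ be an area minimizing integral current without boundary near $0\in\R^{m+k}$, with tangent cone $Q\llbracket\R^m\times\{0\}\rrbracket$ at $0$. Let $E(r)$ be its excess in the cylinder over $B_r$, and let $f_r\colon B_r\to\A_Q(\R^k)$ be its strong Lipschitz approximation (see Section \ref{s:cur}). A \emph{coarse blow-up} is an $L^2(B_1)$ limit of $f_r(r\,\cdot)/(r\sqrt{E(4r)})$ along a sequence $r\downarrow0$.

\begin{theorem}[Area minimizing currents]\label{t:cur}
Assume that $0<E(r)\leq Cr^{\beta_0}$ for some $\beta_0>0$ and all small $r$. If one coarse blow-up $\varphi$ of $T$ at $0$ is regular, then every coarse blow-up at $0$ is a positive multiple of $\varphi$.
\end{theorem}

\begin{remark}
The decay assumed here holds at every flat singular point of singularity degree larger than one \cite{DS23}. We do not prove uniqueness of the tangent \emph{plane} at points of degree one, and we do not treat tangent maps which are not regular.
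\end{remark}

The three theorems come from one inequality. Given $\alpha>0$, set
\[
\lambda:=\alpha(\alpha+m-2),\qquad \kappa:=2\alpha+m-2,\qquad W(c):=\int_{\Sf}\big(|Dc|^2-\lambda|c|^2\big).
\]
The $\alpha$-homogeneous extension $v$ of $c$ satisfies $\Dir(v,B_1)-\alpha\int_\Sf|c|^2=W(c)/\kappa$.

\begin{theorem}[Logarithmic epiperimetric inequality]\label{t:epi}
Let $\varphi$ be regular of degree $\alpha$, with $\|\varphi\|_{L^2(\Sf)}=1$. There are $\eps>0$ and $p\in(1,2)$ such that every $c\in W^{1,2}(\Sf,\A_Q(\R^k))$ with $\|\G(c,\varphi)\|_{L^2(\Sf)}\leq\eps$ and $|W(c)|\leq1$ has an extension $v\in W^{1,2}(B_1,\A_Q(\R^k))$ with
\begin{equation}\label{e:epi}
\kappa\Big(\Dir(v,B_1)-\alpha\int_\Sf|c|^2\Big)\leq W(c)-\eps|W(c)|^p .
\end{equation}
\end{theorem}

The idea of deriving such inequalities from a finite dimensional \L ojasiewicz inequality goes back to \cite{ESV19,CSV20}. The two-sided form is that of \cite{EdSV24}; see also \cite{CV26} for one-phase cones. The multivalued setting has two difficulties of its own.

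First, $c$ may branch along an arbitrary set, and there is no linear structure in which to decompose it. We remove this difficulty by solving an auxiliary minimum problem on a short cylinder, with datum $c$ at one end and no condition at the other. The trace at the free end has lower energy, and it branches as $\varphi$ does. This last fact is a uniform version of \cite[Theorem C]{KW13}, for which we give a proof. Like the arguments of \cite{KW13}, it is a blow-up argument in the spirit of \cite{Sim93}; see \cite{LPZ26} for related work on harmonic spinors.

Second, the branch locus moves. The corresponding variation of $\varphi$ is of order $\rho^{-1/2}$ and has infinite Dirichlet energy. We therefore use two descriptions of the maps near $\varphi$. The first is a hodograph transform (compare \cite{Kru14}), in which $W$ is convex up to a term of finite rank. The second straightens the branch locus by a diffeomorphism, as in Donaldson's deformation theory for branching of order $3/2$ \cite{Don21}. For order $1/2$ no derivatives are lost, and we obtain a finite dimensional analytic reduction.

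The paper is arranged as follows. Section \ref{s:pre} collects the preliminaries, and Section \ref{s:scales} studies minimizers near a simple branch locus. The two descriptions occupy Sections \ref{s:chart} and \ref{s:an}. Theorem \ref{t:epi} is proved in Section \ref{s:epi}, Theorems \ref{t:jac} and \ref{t:dir} in Section \ref{s:uni}, and Theorem \ref{t:cur} in Section \ref{s:cur}.

\section{Notation and preliminaries}\label{s:pre}

\subsection{Multiple valued functions}
We follow \cite{DLS11}: $\A_Q(\R^k)$ is the space of unordered $Q$-tuples, $\G$ is its metric, and $\Dir$ is the Dirichlet energy. We use the following standard facts on $\Dir$-minimizers for a smooth Riemannian metric $g$ (\cite[Chapter 3]{DLS11}, \cite[Sections 6--8]{Stu17}).

Minimizers are locally H\"older continuous. A sequence of minimizers which is bounded in $W^{1,2}$, for smoothly converging metrics, has a subsequence converging to a minimizer, locally uniformly and locally in energy. Where the values split into separated groups, each group is minimizing. Subtracting the average preserves minimality. A non-trivial minimizer does not vanish identically on any small sphere. Finally, the tensor $|Du|^2g-2Du\otimes Du$ is divergence free.

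A dot between vectors of $\C^k$ denotes the complex bilinear product.

\subsection{Almost minimizers and the frequency function}
For $u\in W^{1,2}(B_1,\A_Q(\R^k))$ set $H(r):=\int_{\partial B_r}|u|^2$. We call $u$ an \emph{almost minimizer} if there are $\Lambda,\beta>0$ such that, for all small $r$,
\begin{equation}\label{e:almost}
\Dir(u,B_r)\leq(1+\Lambda r^\beta)\Dir(v,B_r)+\Lambda r^{\beta-1}H(r)\qquad\text{whenever }v=u\text{ on }\partial B_r .
\end{equation}
Where $H>0$, we define
\[
I:=\frac{r\Dir(u,B_r)}{H(r)},\quad c_r:=\frac{u(r\,\cdot)}{\|u(r\,\cdot)\|_{L^2(\Sf)}},\quad \nu:=r\frac{d}{dr}\log\|u(r\,\cdot)\|_{L^2(\Sf)},\quad\sigma:=\|r\partial_rc_r\|_{L^2(\Sf)}.
\]
Since $r^2\int_{\partial B_r}|\partial_ru|^2=(\sigma^2+\nu^2)H$, differentiation gives, for almost every $r$,
\begin{equation}\label{e:I}
rI'=\Dir(c_r,\Sf)-I(I+m-2)+\sigma^2+(\nu-I)^2 .
\end{equation}
The homogeneous extension of $c_r$ of degree $I$ has energy $(\Dir(c_r,\Sf)+I^2)/(2I+m-2)$. Hence, wherever \eqref{e:almost} holds,
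\begin{equation}\label{e:mon}
rI'\geq\sigma^2+(\nu-I)^2-C\Lambda r^\beta(1+I)^2 .
\end{equation}
In normal coordinates, a Riemannian $\Dir$-minimizer satisfies \eqref{e:almost} about every point, with $\beta=1$ and a locally uniform $\Lambda$.

\subsection{Profiles}
A two-valued map with zero average will be called \emph{symmetric}, and written $w$ instead of $\llbracket w\rrbracket+\llbracket-w\rrbracket$. A \emph{profile} is a symmetric map of the form
\[
\omega=\re(Az^{1/2}),\qquad A\in\C^k\setminus\{0\},\quad A\cdot A=0,
\]
where $(z,s)\in\C\times\R^{m-2}$ are Euclidean coordinates on $\R^m$. Its \emph{axis} is $\{z=0\}$. The parameters $(A,z)$ are determined up to $(A,z)\mapsto(e^{-i\tau/2}A,e^{i\tau}z)$. The derivatives of $\omega$ in the remaining parameters are linearly independent and $O(\rho^{-1/2})$, hence square integrable. So, for profiles with $|A|\approx1$ whose axis meets $B_{1/2}$, the $L^2(B_1)$ distance is comparable to the distance between the parameters.

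\begin{lemma}[cf. \cite{KW13}]\label{l:half}
A non-trivial symmetric homogeneous $\Dir$-minimizer vanishing at $0$ has degree at least $1/2$. If the degree is $1/2$, it is a profile.
\end{lemma}

\begin{proof}
In the plane the map is $\re(Az^{n/2})$ with $n\geq1$. If $n=1$, stationarity forces the Hopf differential, a multiple of $A\cdot A/z$, to be holomorphic. In higher dimension, a map with no zero on the sphere is a harmonic polynomial up to sign. Otherwise, the frequency at a zero on the sphere is at least $1/2$ by induction. It is also at most the degree, with equality only if the map is translation invariant in that direction.
\end{proof}

A continuous symmetric map which is uniformly close to a profile has a zero in every normal disc. Indeed, it would otherwise split into two continuous branches on the disc, while it does not split on the boundary circle. We call this the \emph{no gaps} property.

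Finally, let $V$ be a function which changes sign under $\theta\mapsto\theta+2\pi$. We write
\begin{equation}\label{e:modes}
V=\rho^{-1/2}\re\big(e^{i\theta/2}G(\rho,s)\big)+V^\perp,
\end{equation}
where $V^\perp$ contains the Fourier modes $e^{in\theta/2}$ with $|n|\geq3$. The Laplacian acts on the first term as $\partial_\rho^2+\Delta_s$ acts on $G$. For the second, Kato's inequality shows that $\mathbf n:=\|V^\perp\|_{L^2(d\theta)}$ satisfies
\begin{equation}\label{e:kato}
\Delta\mathbf n-\tfrac94\rho^{-2}\mathbf n\geq-\|\Delta V^\perp\|_{L^2(d\theta)} .
\end{equation}

\section{Minimizers near a simple branch locus}\label{s:scales}

Let $\Omega$ be an open subset of a smooth Riemannian $m$-manifold. Let $w$ be a continuous symmetric map on $\Omega$ such that, at each zero $x$, the maps $r^{-1/2}w(\exp_x(r\,\cdot))$ converge to a profile $\omega_x$ as $r\downarrow0$.

\begin{definition}\label{d:scales}
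Continuous symmetric maps $w_j$, of class $C^1$ where they do not vanish, converge to $w$ \emph{at all scales} if:
\begin{itemize}
\item[$(i)$] $w_j\to w$ locally uniformly, and in $C^1_{loc}(\{w\neq0\})$;
\item[$(ii)$] whenever $w_j(x_j)=0$, $x_j\to x\in\Omega$ and $r_j\downarrow0$ along a subsequence, the maps $r_j^{-1/2}w_j(\exp_{x_j}(r_j\,\cdot))$ converge to $\omega_x$ locally uniformly, and in $C^1_{loc}$ off the axis.
\end{itemize}
\end{definition}

\begin{proposition}\label{p:scales}
If symmetric $\Dir$-minimizers $w_j$ converge to $w$ locally uniformly, then they converge at all scales.
\end{proposition}

For a zero $x$ of a symmetric minimizer $u$, we set, in normal coordinates at $x$,
\[
\mathbf f(x,r):=\inf_\omega\frac{\|\G(u,\omega)\|_{L^2(B_r(x))}}{\|u\|_{L^2(B_r(x))}},\qquad
\mathbf F(x,r):=r+\sup\mathbf f(x',r').
\]
The infimum is over profiles with axis through $x$. The supremum is over the zeros $x'\in B_r(x)$ and the radii $r'\leq r$.

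\begin{lemma}\label{l:improve}
There are $\eps_0,\vartheta\in(0,1/4)$, locally uniform in $x$, such that $\mathbf F(x,r)\leq\eps_0$ implies $\mathbf f(x,\vartheta r)\leq\frac14\mathbf F(x,r)$.
\end{lemma}

\begin{proof}
Consider a sequence of minimizers and balls with $\eps_j:=\mathbf F\to0$. Rescale to obtain maps $u_j$ with $u_j(0)=0$ and $\|u_j\|_{L^2(B_1)}=1$. The rescaled metrics are Euclidean up to $O(\eps_j^2)$, which is negligible in what follows. It suffices to show, along a subsequence, that $\limsup\mathbf f(0,\vartheta)/\eps_j\leq C\vartheta^{1/2}$ with $C$ independent of $\vartheta$. After a rotation, the optimal profile in $B_1$ is $\omega_j=\re(A_jz^{1/2})$, and $\omega_j\to\omega=\re(Az^{1/2})$.

\textit{Step 1: estimates near the axis.} Let $x'\in B_{3/4}$ be a zero of $u_j$. The optimal profile in $B_{1/4}(x')$ is $C\eps_j$-close to $\omega_j$, so $x'$ lies within $C\eps_j$ of the axis. From one dyadic scale to the next, the optimal profile at $x'$ changes by a relative amount $C\eps_j$. For large $j$, its parameters $(A',z')$ at any scale $r\leq1/4$ therefore satisfy
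\begin{equation}\label{e:drift}
|A'-A_j|+|dz'-dz|\leq C\eps_jr^{-1/10}.
\end{equation}

Fix a small $\tau$. By the no gaps property we can cover $B_{1/2}\cap\{\rho<\tau\}$ with $C\tau^{2-m}$ balls of radius $2\tau$ centered at zeros. Each contributes at most $C\eps_j^2\tau^{m-1}$ to the next integral, by \eqref{e:drift}. Hence, for large $j$,
\begin{equation}\label{e:noncon}
\int_{B_{1/2}\cap\{\rho<\tau\}}\G(u_j,\omega_j)^2\leq C\eps_j^2\tau .
\end{equation}

Let $d$ be the distance from the zero set of $u_j$. At a point with $d>0$, compare $u_j$ with the optimal profile at scale $2d$ about the nearest zero. By the no gaps property, the point is at distance at least $d/2$ from the axis of that profile. Interior estimates and \eqref{e:drift} give $|Du_j|\leq Cd^{-6/10}$ and $|D_su_j|\leq C\eps_jd^{-7/10}$. Moreover, at every scale $r$ the zero set lies within $o(1)\,r$ of an $(m-2)$-plane, as $j\to\infty$. Iterated coverings then give $|\{d<t\}\cap B_{1/2}|\leq Ct^{19/10}$. Consequently
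\begin{equation}\label{e:tube}
\int_{B_{1/2}\cap\{\rho<\tau\}}|Du_j||D_su_j|\leq C\eps_j\tau^{1/2}.
\end{equation}

\textit{Step 2: the linearized problem.} A subsequence of $(u_j-\omega_j)/\eps_j$ converges smoothly, off the axis, to a harmonic function $V$. For each $s$ there is a zero $(a_j,s)$ of $u_j$ with $|a_j|\leq C\eps_j$. Comparing $u_j(z,s)$ with the optimal profile at this zero and at scale $2\rho$, we find
\[
V(z,s)=-D_z\omega\;a(s)+O(\rho^{2/5}),\qquad|a(s)|\leq C,
\]
near the axis in $B_{1/2}$. In the notation of \eqref{e:modes}, $V^\perp$ tends to zero on the axis, while $G$ is bounded and harmonic, with $G(0,s)=-\frac12\bar A\,\bar a(s)\in\C\bar A$. Since $u_j(0)=0$, we have $G(0,0)=0$.

We claim that $A\cdot G$ satisfies the Neumann condition at $\rho=0$. Test stationarity with the field $\zeta(s)\eta(\rho/\tau)e$, where $e\in\C$ is constant, $\zeta$ is a test function, and $\eta$ equals $1$ near $0$ and vanishes on $[1,\infty)$. The terms containing $D\zeta$ are bounded by \eqref{e:tube}. The others are supported where $\rho\approx\tau$. Up to $O(\eps_j^2)$ and a constant factor, they equal
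\[
\re\int\zeta\,\tau^{-1}\eta'(\rho/\tau)\,e\,e^{i\theta}\,\partial_zu_j\cdot\partial_zu_j .
\]
Now $\partial_zu_j\cdot\partial_zu_j=\frac12\eps_jz^{-1/2}A\cdot\partial_zV+o(\eps_j)$, and the coefficient of $e^{-i\theta/2}$ in $\partial_zV$ is $\frac14\rho^{-1/2}\partial_\rho G$. Dividing by $\eps_j$, we obtain
\[
\iint\zeta(s)\,\tau^{-1}\eta'(\rho/\tau)\,A\cdot\partial_\rho G\,d\rho\,ds=O(\tau^{1/2}).
\]
The function $\rho\mapsto\int\zeta\,A\cdot\partial_\rho G\,ds$ has the bounded derivative $-\int\Delta\zeta\,A\cdot G\,ds$. It therefore tends to zero with $\rho$, which is the claim.

\textit{Step 3: conclusion.} The component of $G$ along $\bar A$ extends harmonically by even reflection, and the orthogonal components by odd reflection. Thus
\[
G=\bar A\,l(s)+\rho A'+O(\rho^2+|s|^2),\qquad l\text{ linear},\quad A\cdot A'=0 .
\]
The first two terms are the derivative of a curve of profiles with axis through $0$: $l$ tilts the axis, and $A'$ is tangent to $\{A\cdot A=0\}$. Next, $C(C'\rho+|s-s_0|^2)$ is a supersolution for \eqref{e:kato} if $C'$ is large, so $|V^\perp|\leq C\rho$ in $B_{1/4}$. We can therefore choose profiles $\omega_j'$, with axis through $0$ and $C\eps_j$-close to $\omega_j$, such that the limit of $(u_j-\omega_j')/\eps_j$ has $L^2(B_\vartheta)$ norm at most $C\vartheta^{1/2}\|\omega\|_{L^2(B_\vartheta)}$. By \eqref{e:noncon} nothing concentrates on the axis, and the lemma follows.
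\end{proof}

\begin{proof}[Proof of Proposition \ref{p:scales}]
Condition $(i)$ holds because the sheets are harmonic. Let $x_j\to x$ and $r_j\downarrow0$ be as in $(ii)$. The frequency of $w$ at $x$ is $1/2$. By \eqref{e:mon} and the convergence of the energies, every limit of the $L^2$-normalized rescalings of $w_j$ at $(x_j,r_j)$ has frequency at most $1/2$ at all radii. It is a profile by Lemma \ref{l:half}. Hence there is $r_0>0$ such that, for large $j$, $\mathbf F(x',r_0)\leq\eps_0$ at all zeros $x'$ of $w_j$ near $x$.

Applying Lemma \ref{l:improve} at all zeros in $B_{r/2}(x')$ and all radii below $r/2$ gives $\mathbf F(x',\vartheta r/2)\leq\frac12\mathbf F(x',r)$ for $r\leq r_0$. So $\mathbf f(x_j,r)\leq Cr^b$ for some $b>0$, uniformly in $j$. The optimal profiles at $x_j$ at any two scales below $r$ then differ by a relative amount $Cr^b$. Letting first $j\to\infty$ and then $r\to0$, we get the convergence in $(ii)$ in $L^2_{loc}$. Minimality and harmonicity upgrade it to the required one.
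\end{proof}

\section{A chart in which the energy is convex}\label{s:chart}

Until the end of Section \ref{s:epi} we fix a regular $\varphi$, normalized and restricted to $\Sf$.

\subsection{Moving the branch locus}
Let $U_\delta:=\{\rho<\delta\}$, and let $U:=U_{\delta_0}$ for a small $\delta_0$. The equation $(\Delta+\lambda)w=0$ and Lemma \ref{l:half} give
\[
w=w_0+O(\rho^{3/2}),\qquad w_0:=\re(A(s)z^{1/2}),\qquad A\cdot A=0,\quad A\neq0,
\]
with $A$ smooth, and this expansion may be differentiated. The complex notation refers to a local frame of the normal bundle of $Z$ and to a choice of the square root. Globally $A$ is a section of a vector bundle with a metric connection, and our constructions do not depend on these choices.

Let $\mathbf p=\mathbf p(s)$ be the orthogonal projection of $\R^k$ onto the plane spanned by the real and imaginary parts of $A$, and let $\mathbf p^\perp:=1-\mathbf p$. Identifying this plane locally with $\C$, we see that $w_0$ is a multiple of $z^{1/2}$. In particular $\mathbf pD_zw$ is invertible on $U\setminus Z$, with inverse of size $\rho^{1/2}$.

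The graph of $\varphi$ over $\Sf\setminus Z$ is a $Q$-sheeted covering $\Gamma$. We give it the pulled back metric, and regard $\varphi$ as a function on it. Over $U\setminus Z$, the covering consists of a double cover $\tilde U$ and of $Q-2$ sheets which extend across $Z$. On $\tilde U$, a function $v\colon\Gamma\to\R^k$ has an even part $v^e$ and an odd part $v^o$. Regularity of $v^e$, and of $v$ on the other sheets, is always understood across $Z$.

Let $\psi$ be a Lipschitz vector field, tangent to the normal discs and compactly supported in $U$, and let $y\in W^{1,2}(\Gamma,\R^k)$. For $\xi=(\psi,y)$ set
\begin{align*}
[\xi]&:=\sup_U\big(|\psi|+|D\psi|+\rho^{-1/2}|y^o|+\rho^{1/2}|Dy^o|\big),\\
\|\xi\|^2&:=\int_U\rho^{-1}\big(|\psi|^2+|D\psi|^2\big)+\int_\Gamma\big(|y|^2+|Dy|^2\big),
\end{align*}
and let $\mathscr Z:=\{\xi:[\xi]<\infty\}$. When $[\xi]$ is small, $\Phi(z,s):=(z+\psi,s)$ is bi-Lipschitz. We then define a $Q$-valued map $u[\xi]$ on $\Sf$. Its values are those of $v:=\varphi+y$, except that over $U$ the two values on $\tilde U$ are replaced by $v^e\pm v^o\circ\Phi^{-1}$. Set
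\[
\cW(\xi):=W(u[\xi]),\qquad B:=\tfrac12D^2\cW(0),\qquad V_\xi:=y-D_zw\,\psi .
\]

After a change of variables, the integrand of $\cW$ is quadratic in $(v,Dv)$, with coefficients analytic in $(\psi,D\psi)$. Since $|Dv^o|\leq C\rho^{-1/2}$, the functional $\cW$ is analytic for the norm $[\,\cdot\,]+\|\cdot\|$, the form $B$ is bounded for $\|\cdot\|$, and
\begin{equation}\label{e:hess}
\big|D^2\cW(\xi)[\eta,\eta]-2B(\eta,\eta)\big|\leq C[\xi]\,\|\eta\|^2 .
\end{equation}

If $\xi$ is smooth and $\psi$, $y^o$ vanish near $Z$, then $u[\tau\xi]$ is given by the function $\varphi+\tau V_\xi+O(\tau^2)$ on $\Gamma$. Since $(\Delta+\lambda)\varphi=0$, polarization, locality and density give
\begin{equation}\label{e:B}
B(\xi,\eta)=\int_\Gamma\big(DV_\xi\cdot DV_\eta-\lambda V_\xi\cdot V_\eta\big)
\end{equation}
for all $\xi,\eta\in\mathscr Z$ such that the components $\psi$, $y^o$ of $\xi$ vanish near $Z$. Suppose now that $V_\xi=0$. Then $|\psi|\leq C\rho$, so $\xi$ is the limit in $\|\cdot\|$ of its truncations away from $Z$, and $B(\xi,\cdot)=0$. Thus \emph{$B(\xi,\eta)$ depends only on $V_\xi$ and $V_\eta$}.

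To remove this redundancy, let $\chi(\rho)$ be a cut-off function, equal to $1$ near $Z$ and compactly supported in $U$, and define
\[
\mathscr Z_\chi:=\big\{\xi\in\mathscr Z:\ \chi\,\mathbf py^o+(1-\chi)\,\mathbf pD_zw\,\psi=0\big\}.
\]
The condition is equivalent to $\psi=-\chi(\mathbf pD_zw)^{-1}\mathbf pV_\xi^o$. Hence each $\xi\in\mathscr Z$ has a unique representative in $\mathscr Z_\chi$ with the same $V_\xi$. Changing $\chi$ alters this representative only away from $Z$, so it changes $\|\cdot\|$ into an equivalent norm. On $\mathscr Z_\chi$ we have $|V_\xi|\approx\rho^{-1/2}|\psi|+|y|$, after summing over each fiber of $\Gamma$.

\subsection{Coercivity}

\begin{lemma}\label{l:coer}
There are a cut-off function $\chi$ and functions $b_1,\dots,b_J\in C^\infty_c(\Gamma,\R^k)$, vanishing on the part of $\tilde U$ over $\mathrm{spt}\,\chi$, such that
\[
B(\xi,\xi)+|\ell(\xi)|^2\geq C^{-1}\|\xi\|^2\quad\text{on }\mathscr Z_\chi,\qquad\text{where }\ \ell_i(\xi):=\int_\Gamma y\cdot b_i .
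\]
\end{lemma}

\begin{proof}
Fix any cut-off function $\chi_0$. We first prove that
\begin{equation}\label{e:gard}
B(\xi,\xi)\geq C^{-1}\|\xi\|^2-C\|V_\xi\|_{L^2}^2\qquad\text{on }\mathscr Z_{\chi_0}.
\end{equation}
This space is stable under multiplication by smooth functions on $\Sf$, and a partition of unity $\sum\zeta_i^2=1$ produces errors bounded by $C\|\xi\|\|V_\xi\|_{L^2}$. In view of \eqref{e:B}, we may thus assume that $y=y^o$ and that $\xi$ is supported in a ball of small radius $r$ centered on $Z$. There $\mathbf py=0$, so $|\mathbf pDy|\leq C|y|$, while $|\mathbf p^\perp Dw|\leq C\rho^{1/2}$. Hence the terms of $B$ which couple $\psi$ and $y$ are bounded by $Cr\|\xi\|^2+C\|\xi\|\|V_\xi\|_{L^2}$. Freezing the coefficients produces errors of the same kind.

What remains is $\int|Dy|^2$, together with the second variation of the Euclidean energy of $w_0\circ\Phi^{-1}$, with $A$ constant. If $\Psi$ is the $z$-component of $\Phi^{-1}$, this energy is a positive multiple of
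\[
\int\frac{|D\Psi|^2}{|\Psi|}=\int\frac{2\det D_z\Psi}{|\Psi|}+\int\frac{4|\partial_{\bar z}\Psi|^2+|D_s\Psi|^2}{|\Psi|}.
\]
The first integral on the right does not depend on $\psi$. The quadratic part of the second is $\int\rho^{-1}(4|\partial_{\bar z}\psi|^2+|D_s\psi|^2)$. This controls $\int\rho^{-1}|D\psi|^2$, because $|z|^{-1}$ is an $A_2$ weight in the plane and the Beurling transform is bounded on $L^2$ for such weights \cite{CF74}. This proves \eqref{e:gard}.

Let $\tilde U_\delta$ be the part of $\tilde U$ over $U_\delta$. Sobolev's inequality, on radial segments for $\psi$ and on normal discs for $y$, gives $\|V_\xi\|^2_{L^2(\tilde U_\delta)}\leq C\delta\|\xi\|^2$. For small $\delta$ we may therefore compute the last term of \eqref{e:gard} on $\Gamma\setminus\tilde U_\delta$ only. By Rellich's theorem, it is then bounded by an arbitrarily small multiple of $\|\xi\|^2$ plus $\sum_i(\int V_\xi\cdot b_i)^2$, for finitely many $b_i$ supported outside the closure of $\tilde U_\delta$. It remains to take $\chi$ supported in $U_\delta$ and to pass from $\mathscr Z_{\chi_0}$ to $\mathscr Z_\chi$.
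\end{proof}

We fix $\chi$ and $\ell$ as in the lemma. By \eqref{e:hess} there is $\eps_1>0$ such that, for every $q\in\R^J$, the functional
\begin{equation}\label{e:Wq}
\cW_q(\xi):=\cW(\xi)+|\ell(\xi)-q|^2
\end{equation}
is uniformly convex, for the norm $\|\cdot\|$, on $\{\xi\in\mathscr Z_\chi:[\xi]\leq\eps_1\}$.

\subsection{The range of the chart}
A continuous $Q$-valued map which is uniformly close to $\varphi$ has, over a neighborhood of $\bar U$, exactly two values near $h\pm w$. We call half their difference its \emph{odd part}. We regard maps on $\Sf$ also as maps on the cylinder $\R\times\Sf$, independent of $t\in\R$.

\begin{lemma}\label{l:chart}
Let continuous $Q$-valued maps $u_j$ converge uniformly to $\varphi$ near $\{t_0\}\times\Sf$. Assume that their odd parts $w_j$ converge to $w$ at all scales, and that $u_j(t_0)\in W^{1,2}(\Sf)$. Then, for large $j$, $u_j(t_0)=u[\xi_j]$ with $\xi_j\in\mathscr Z_\chi$ and $[\xi_j]+|\ell(\xi_j)|\to0$.
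\end{lemma}

\begin{proof}
The complex squares $F_j:=(\mathbf pw_j)^2$ and $F:=(\mathbf pw)^2$ are single valued. The map $F$ is $C^1$ and, on each normal disc, $C^1$-close to a linear isomorphism.

Let $x_j\to x\in\R\times Z$ with $w_j(x_j)\neq0$. Rescale about the zero of $w_j$ nearest to $x_j$, by its distance from $x_j$. By the no gaps property, the rescaled points stay away from the axis of $\omega_x$. Since $\mathbf p^\perp\omega_x=0$, Definition \ref{d:scales}$(ii)$ gives
\begin{equation}\label{e:near}
DF_j(x_j)\to DF(x),\qquad\Big(\frac{|\mathbf p^\perp w_j|}{|w_j|}+|w_j||D(\mathbf p^\perp w_j)|\Big)(x_j)\to0 .
\end{equation}
The same condition shows that, for large $j$, the zero set of $w_j$ has no density points, and so has measure zero. It follows that $F_j\to F$ in the Lipschitz norm.

Now restrict to $t=t_0$. We must solve
\[
\chi\,\mathbf p(w_j\circ\Phi-w)+(1-\chi)\,\mathbf pD_zw\,\psi=0 .
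\]
On compact subsets of $U\setminus Z$, the implicit function theorem gives a unique small solution $\psi_j$, and $\psi_j\to0$ in $C^1$. Where $\chi=1$, the equation is $F_j(z+\psi,s)=F(z,s)$, together with a choice of the sign of $w_j\circ\Phi$. The contraction principle gives a unique small solution there, and it tends to zero in the Lipschitz norm.

Set $y_j^o:=w_j\circ\Phi_j-w$. Near $Z$ we have $y_j^o=\mathbf p^\perp w_j\circ\Phi_j-\mathbf p^\perp w$ and $|w_j\circ\Phi_j|\approx\rho^{1/2}$. So \eqref{e:near}, together with $\mathbf p^\perp w=O(\rho^{3/2})$, yields $[\xi_j]\to0$. The other components of $y_j$ are read off from $u_j(t_0)$, and they tend to zero uniformly.
\end{proof}

\section{The analytic reduction}\label{s:an}

\begin{proposition}\label{p:red}
For small $q\in\R^J$, the functional $\cW_q$ has a critical point $\xi_q$ in $\mathscr Z_\chi$, and $[\xi_q]\to0$ as $q\to0$. The function $f(q):=\cW_q(\xi_q)$ is real analytic, with $f(0)=0$ and $\nabla f(q)=2(q-\ell(\xi_q))$.
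\end{proposition}

\subsection{The Euler--Lagrange map}
Let $\gamma:=1/4$. A function belongs to $C^j_\mu$ if, on each ball of radius $\rho/2$ centered at distance $\rho$ from $Z$, its scale invariant $C^{j,1/2}$ norm is at most $C\rho^\mu$.

For a section $b$ of a bundle over $Z$, let $\mathcal Eb(\rho,s)$ be its mollification at scale $\rho$, defined with a smooth radial kernel and parallel transport. If $b\in C^{j,\gamma}$ with $j\in\{0,1\}$, then $\mathcal Eb$ is a $C^{j,\gamma}$ extension of $b$, and its derivatives of order $i>j$ are $O(\rho^{j+\gamma-i})$. If $j=1$, then $\partial_\rho\mathcal Eb=0$ on $Z$.

Let $X$ be the Banach space of pairs $x=(a,y)$ of the following kind. The first entry is a $C^{1,\gamma}$ normal field on $Z$. The second is a $C^{2,1/2}$ function on $\Gamma$, except that its odd part has the form
\[
y^o=\chi\re\big(\mathcal EA_y\,z^{1/2}\big)+y',\qquad A_y\in C^{0,\gamma}(Z),\quad y'\in C^2_{1/2+\gamma}.
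\]
Let $Y$ be the space of pairs $(F,R)$, where $F$ is a $C^{0,1/2}$ function on $\Gamma$, except that $F^o\in C^0_{\gamma-3/2}$, and $R$ is a $C^{0,\gamma}$ section of the bundle over $Z$ to which $A\cdot A_y$ belongs.

Let $\Sigma_a(s)$ be the Gram matrix of the differentials of the two components of $z-a(s)$, computed at the point $(a(s),s)$. It is analytic in $(a,\nabla a)$, and equals $\mathrm{Id}+O(|a|^2+|\nabla a|^2)$. Define
\[
\psi_a:=\chi\big(\mathcal Ea+\mathcal E(\Sigma_a^{1/2}-\mathrm{Id})\,z\big),\qquad\xi(x):=(\psi_a,y)\in\mathscr Z .
\]
The map $x\mapsto\xi(x)$ is analytic near $0$, with differential $(\chi\mathcal Ea,y)$ at $0$.

Let $\Delta_a$ be the Laplacian of the metric pulled back by $\Phi_a=\mathrm{id}+\psi_a$. The second term of $\psi_a$ makes the components of $dz$ orthonormal along $Z$ in this metric. Hence
\[
\Delta_a=\Delta_z+O(\rho^\gamma)D_z^2+O(1)D_sD+O(\rho^{\gamma-1})D,
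\]
with coefficients which depend analytically on $a$ in $C^0_\gamma$, $C^0_0$ and $C^0_{\gamma-1}$ respectively. For $v=\varphi+y$, both $\Delta_zv^o$ and $D_sDv^o$ lie in $C^0_{\gamma-3/2}$. We thus obtain an analytic map $M=(M_1,M_2)$ from a neighborhood of $0$ in $X$ to $Y$ by setting
\[
M_1(x):=(\Delta+\lambda)v,\qquad M_2(x):=(A+A_y)\cdot(A+A_y),
\]
where $\Delta$ is replaced by $\Delta_a$ on the odd part. We have $M(0)=0$. Differentiating the identity $(\Delta_a+\lambda)(w\circ\Phi_a)=0$, we find that $L:=DM(0)$ is given by
\[
L(a,y)=\big((\Delta+\lambda)(y-D_zw\,\chi\mathcal Ea),\ 2A\cdot A_y\big).
\]

The map $M$ represents the first variation. Precisely, for $\eta=(\hat\psi,\hat y)\in\mathscr Z$,
\begin{equation}\label{e:first}
D\cW(\xi(x))[\eta]=-2\int_\Gamma M_1(x)\cdot\big(\hat y-Dv^o(D\Phi_a)^{-1}\hat\psi\big)+O\big(\sup|M_2(x)|\,\sup|\hat\psi|\big),
\end{equation}
where the odd parts are integrated in the pulled back metric. The integrand is $O(\rho^{\gamma-2})$, so the integral converges. To prove \eqref{e:first}, integrate by parts outside $U_r$. The boundary term due to $\hat y$ tends to zero with $r$. The one due to $\hat\psi$ is the flux through $\partial U_r$ of the tensor $|Dv^o|^2g-2Dv^o\otimes Dv^o$, up to $o(1)$. Modulo $O(r^{\gamma-1})$, the normal components of this tensor are those for $\re((A+A_y)z^{1/2})$ in the flat metric, and they are bounded by $C|M_2|/r$. Letting $r\to0$ gives \eqref{e:first}.

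\subsection{The linearized operator}

\begin{lemma}\label{l:fred}
The operator $L\colon X\to Y$ is Fredholm of index zero.
\end{lemma}

\begin{proof}
\textit{Step 1: the model.} Let $\Delta_0$ be the Laplacian of the metric on the normal bundle of $Z$ defined by the normal connection. For odd $y$ on $\tilde U$ vanishing at $\rho=\delta_0$, set
\[
L_0(a,y):=(\Delta_0V,\,2A\cdot A_y),\qquad V:=y-D_zw_0\,\chi\mathcal Ea .
\]
We show that $L_0$ is an isomorphism. Both \eqref{e:modes} and \eqref{e:kato} apply to $\Delta_0$, with $\Delta_s$ the connection Laplacian on $Z$. So the problem $L_0(a,y)=(F,R)$ splits into two.

The first is $\Delta_0V^\perp=F^\perp$, with $V^\perp\in C^2_{1/2+\gamma}$. Since $(\frac12+\gamma)^2<\frac94$, a multiple of $\rho^{1/2+\gamma}$ is a barrier for \eqref{e:kato}. Solving on $\{r<\rho<\delta_0\}$, letting $r\to0$ and using interior estimates, we obtain a solution. It is unique by the maximum principle.

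For the second, observe that $(a,y)\mapsto G$ identifies the remaining unknowns with the functions $G\in C^{1,\gamma}([0,\delta_0]\times Z)$ such that $D^2G\in C^0_{\gamma-1}$, $G(0)\in\C\bar A$ and $G(\delta_0)=0$. Indeed, $G(0)=-\frac12\bar A\bar a$ and $\partial_\rho G(0)=A_y$. The equations become
\[
(\partial_\rho^2+\Delta_s)G=F_1\in C^0_{\gamma-1},\qquad2A\cdot\partial_\rho G(0)=R .
\]
This is a Neumann condition for the component along $\bar A$, while the orthogonal components satisfy a Dirichlet condition. It is the problem associated with the coercive form $\int|\nabla G|^2$. Moreover $F_1=\partial_\rho\int_0^\rho F_1$, and the primitive belongs to $C^{0,\gamma}$ because $\gamma<1/2$. The Lax--Milgram lemma and the Schauder estimates in divergence form give a unique solution in $C^{1,\gamma}$. Interior estimates, applied to $G$ minus its first order Taylor polynomials, give $D^2G\in C^0_{\gamma-1}$.

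\textit{Step 2: the Dirichlet problem on $\tilde U$.} We have $\Delta-\Delta_0=O(\rho)D^2+O(1)D$. For $\psi=\chi\mathcal Ea$, commuting derivatives in the equation for $w$ gives
\[
(\Delta+\lambda)(Dw\,\psi)=Dw\,\Delta\psi+2\langle\nabla^2w,\nabla\psi\rangle+O(|Dw||\psi|).
\]
Both this expression and $\Delta_0(D_zw_0\,\psi)$ equal $D_zw_0\,\Delta_0\psi+2\langle D_z^2w_0,D_z\psi\rangle$, up to $O(\rho^{-1/2})\|a\|_{C^{1,\gamma}}$. Hence $L-L_0$ is bounded from $X$ to $C^0_{-1/2}\times\{0\}$. In particular, the $Y$ norm of $(L-L_0)x$ over $U_r$ is at most $Cr^{1-\gamma}\|x\|_X$. Take $r$ small, and use Step 1 together with the Schauder estimates away from $Z$. For $L_\tau:=(1-\tau)L_0+\tau L$ and $\tau\in[0,1]$ we get
\begin{equation}\label{e:semi}
\|x\|_X\leq C\big(\|L_\tau x\|_Y+\sup|a|+\sup|y|\big).
\end{equation}
The last two terms are compact, so each $L_\tau$ is semi-Fredholm. By homotopy invariance of the index, the odd Dirichlet problem for $L$ on $\tilde U$ is Fredholm of index zero.

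\textit{Step 3: gluing.} Cut $\Gamma$ along $\partial\tilde U$, and impose the conditions $y_{\rm in}=\tau y_{\rm out}$ and $\partial_\rho y_{\rm out}=\tau\partial_\rho y_{\rm in}$. They are elliptic for every $\tau\in[0,1]$. By \eqref{e:semi} and the Schauder estimates, all these problems are semi-Fredholm. For $\tau=1$ we recover $L$. For $\tau=0$ we obtain the problem of Step 2, a classical Dirichlet problem for $y^e$, and a classical Neumann problem outside $\tilde U$. Each has index zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:red}]
We solve the equation
\begin{equation}\label{e:fam}
M(x)=\Big(\sum_i\big(\ell_i(\xi(x))-q_i\big)b_i,\ 0\Big).
\end{equation}
Its linearization at $x=0$, $q=0$ has index zero by Lemma \ref{l:fred}. Let $(a,y)$ be in its kernel, and set $\xi:=(\chi\mathcal Ea,y)$. Apply \eqref{e:first} at $x=\tau(a,y)$, where $M_2(x)=O(\tau^2)$, and differentiate at $\tau=0$. This gives $B(\xi,\eta)=-\ell(\xi)\cdot\ell(\eta)$ for all $\eta\in\mathscr Z_\chi$. Taking for $\eta$ the representative of $\xi$, we deduce from Lemma \ref{l:coer} that $V_\xi=0$. The term of order $\rho^{-1/2}$ then gives $a=0$, and so $y=0$.

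By the analytic implicit function theorem, \eqref{e:fam} has an analytic solution $x(q)$ with $x(0)=0$. By \eqref{e:first}, $\xi(x(q))$ is critical for $\cW_q$ in every direction $(\hat\psi,\hat y)$ with $\mathrm{spt}\,\hat\psi\subset\mathrm{spt}\,\chi$. Therefore $\cW_q(\xi(x(q)))$ is analytic in $q$, with gradient $2(q-\ell)$.

As $q\to0$, we have $\Phi_a\to\mathrm{id}$ in $C^1$ and $[\xi(x(q))]\to0$. So the odd parts of $u[\xi(x(q))]$ converge to $w$ at all scales. By Lemma \ref{l:chart}, $u[\xi(x(q))]=u[\xi_q]$ with $\xi_q\in\mathscr Z_\chi$ and $[\xi_q]\to0$. The two representations differ by composition with a bi-Lipschitz map, which preserves the normal discs and is the identity on $Z$ and outside $\mathrm{spt}\,\chi$. This composition is an affine map of $\mathscr Z$ which preserves $\cW_q$ and $\ell$. Hence $\xi_q$ is critical as well.
\end{proof}

\section{The epiperimetric inequality: proof of Theorem \ref{t:epi}}\label{s:epi}

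We work on the half cylinder $[0,\infty)\times\Sf$. If $u(0)=c$, if $u(t)$ is constant for large $t$, and if $v(e^{-t}x):=e^{-\alpha t}u(t,x)$, then an integration by parts shows that the left-hand side of \eqref{e:epi} equals
\[
\mathcal S(u):=\kappa\int_0^\infty e^{-\kappa t}\big(\|\partial_tu\|^2_{L^2(\Sf)}+W(u(t))\big)\,dt .
\]
By the \L ojasiewicz inequality \cite{Loj65}, the analytic function $f$ satisfies $|f|^p\leq C|\nabla f|^2$ near $0$, for some $p\in(1,2)$.

\textit{Step 1: traces in the chart.} Let $c=u[\xi]$, where $\xi\in\mathscr Z_\chi$, $[\xi]+|\ell(\xi)|$ is small, and $W(c)\leq1$. Take $q:=\ell(\xi)$, so that $\cW_q(\xi)=W(c)$, and set $\mathsf g:=W(c)-f(q)$. The uniform convexity of \eqref{e:Wq} and Proposition \ref{p:red} give
\[
\|\xi-\xi_q\|^2\leq C\mathsf g,\qquad|f(q)|^p\leq C|\ell(\xi-\xi_q)|^2\leq C\mathsf g .
\]
Since $\mathsf g$ is bounded, it follows that $|W(c)|^p\leq C\mathsf g$.

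For $\tau\in(0,1)$ let $u(t):=u[\xi+\tau\min\{t,1\}(\xi_q-\xi)]$. By convexity, and because $\cW\leq\cW_q$, we have $W(u(t))\leq W(c)-\tau\min\{t,1\}\mathsf g$. Also $\|\partial_tu\|_{L^2}^2\leq C\tau^2\|\xi-\xi_q\|^2\leq C\tau^2\mathsf g$. Fixing $\tau$ small, we find $\eps_2>0$ with
\begin{equation}\label{e:step1}
\mathcal S(u)\leq W(c)-\eps_2|W(c)|^p .
\end{equation}

\textit{Step 2: the free end problem.} Let now $c$ be any trace with $|W(c)|\leq1$, and set $t_0:=1/(2\kappa)$. We minimize
\[
\int_0^{t_0}\big(K(t)+W(u(t))\big)\,dt,\qquad K(t):=\|\partial_tu\|^2_{L^2(\Sf)},
\]
subject only to $u(0)=c$. The function $\mathsf c(t):=\cos(\sqrt\lambda(t-t_0))$ is positive on $[0,2t_0]$, because $4\lambda\leq\kappa^2$. If $u=\mathsf c\,\tilde u$, the functional equals $\iint\mathsf c^2|D\tilde u|^2$ plus a constant which depends only on $c$. Hence a minimizer exists. Moreover, after even reflection across $t=t_0$, the map $\tilde u$ is $\Dir$-minimizing on $(0,2t_0)\times\Sf$ for the metric $\mathsf c^{4/(m-2)}(dt^2+g_\Sf)$.

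Reparametrizing $t$ shows that $W(u(t))-K(t)$ is almost everywhere equal to a constant $W_*$. Comparison with the constant path gives
\begin{equation}\label{e:K}
2\int_0^{t_0}K\leq t_0\,\mathsf d,\qquad\mathsf d:=W(c)-W_* .
\end{equation}
Comparison with the path stopped at time $t$ gives $2\int_t^{t_0}K\leq(t_0-t)K(t)$. Integrating this differential inequality, we get $\int_t^{t_0}K=O((t_0-t)^2)$. So $K\to0$ along a sequence $t\uparrow t_0$ on which $W(u(t))=W_*+K(t)$. By lower semicontinuity, the free trace $c':=u(t_0)$ satisfies $W(c')\leq W_*$.

Follow $u$ up to time $t_0$, and then any path $u'$ starting from $c'$. By \eqref{e:K}, the resulting path has
\begin{equation}\label{e:concat}
\mathcal S\leq W_*+\tfrac12\mathsf d+e^{-1/2}\big(\mathcal S(u')-W_*\big)=W(c)-\tfrac12\mathsf d+e^{-1/2}\big(\mathcal S(u')-W_*\big).
\end{equation}

\textit{Step 3: conclusion.} We claim that there is $\eps_3\in(0,1)$ such that Step 1 applies to $c'$ whenever $\|\G(c,\varphi)\|_{L^2}\leq\eps_3$ and $\mathsf d\leq\eps_3$. Indeed, consider traces $c_j\to\varphi$ with $\mathsf d_j\to0$. By \eqref{e:K}, the reflected minimizers $u_j$ have bounded energy and converge to $\varphi$ in $L^2$, hence locally uniformly. Proposition \ref{p:scales} applies to the odd parts of $u_j/\mathsf c$. So the odd parts of $u_j$ converge to $w$ at all scales, and the claim follows from Lemma \ref{l:chart}.

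If $\mathsf d>\eps_3$, take $u'$ constant. Then \eqref{e:concat} gives $\mathcal S\leq W(c)-\eps_3/2$, which implies \eqref{e:epi}.

If $\mathsf d\leq\eps_3$, take $u'$ from Step 1. The numbers $W(c')\leq W_*$ lie in a fixed bounded interval. After decreasing $\eps_2$, the function $s\mapsto s-\eps_2|s|^p$ is increasing there. Then \eqref{e:step1} gives $\mathcal S(u')\leq W_*-\eps_2|W_*|^p$, and so
\[
\mathcal S\leq W(c)-\tfrac12\mathsf d-e^{-1/2}\eps_2|W_*|^p .
\]
Since $|W(c)|^p\leq C(\mathsf d+|W_*|^p)$, the theorem is proved. \qed

\section{Uniqueness: proofs of Theorems \ref{t:jac} and \ref{t:dir}}\label{s:uni}

\begin{theorem}\label{t:almost}
Let $\varphi$ be as in Theorem \ref{t:epi}. Let $u$ be an almost minimizer with $H(r)>0$ for small $r$, and with $I(r)\to\alpha$ as $r\downarrow0$. If $c_{r_j}\to\varphi$ in $L^2(\Sf)$ for some $r_j\downarrow0$, then there is $b>0$ such that, for small $r$,
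\[
\|\G(c_r,\varphi)\|_{L^2(\Sf)}+|I(r)-\alpha|\leq C|\log r|^{-b}.
\]
\end{theorem}

\begin{proof}
Set $d:=I-\alpha$ and $W:=W(c_r)$. By \eqref{e:mon} we have $d\geq-Cr^\beta$, and \eqref{e:I} reads
\[
rd'=W-\kappa d-d^2+\sigma^2+(\nu-I)^2 .
\]
Suppose that $r$ is small and that $\|\G(c_r,\varphi)\|_{L^2}\leq\eps$. We claim that
\begin{equation}\label{e:claim}
W-\kappa d\geq C^{-1}|d|^p-Cr^\beta .
\end{equation}
This is clear if $W>1$. If $W\leq1$, the $\alpha$-homogeneous competitor in \eqref{e:almost} gives $\kappa d\leq W+Cr^\beta$, so that $W\geq-1$. The competitor of Theorem \ref{t:epi} then gives $W-\kappa d+Cr^\beta\geq\eps|W|^p$. Since $\kappa|d|\leq|W|+|W-\kappa d|$, this implies \eqref{e:claim}.

As $p<2$, the term $d^2$ can be absorbed. For a large constant $C_1$, the positive function $D:=d+C_1r^\beta$ therefore satisfies
\begin{equation}\label{e:ode}
rD'\geq\sigma^2+C^{-1}D^p,\qquad\text{and hence}\qquad\sigma\leq Cr\,(D^{1-p/2})' .
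\end{equation}
So, as long as $c_r$ stays $\eps$-close to $\varphi$, the curve $r\mapsto c_r$, $r\leq r_j$, has length at most $CD(r_j)^{1-p/2}$ in $L^2$. For large $j$ it never leaves the neighborhood, and it converges to $\varphi$. Integrating \eqref{e:ode} gives $D\leq C|\log r|^{-1/(p-1)}$, and the estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:jac}]
Use normal coordinates at $x$ and an orthonormal frame of the normal bundle to identify sections with maps into $\A_Q(\R^k)$. The Jacobi functional is the integral of $|\nabla^\perp v|^2$ plus a bounded quadratic form in $v$. Hence, by the Poincar\'e inequality,
\[
|\mathrm{Jac}(v,B_r)-\Dir(v,B_r)|\leq Cr\Dir(v,B_r)+\frac Cr\int_{B_r}|v|^2\leq Cr\Dir(v,B_r)+C\int_{\partial B_r}|v|^2 .
\]
Thus $N$ satisfies \eqref{e:almost} with $\beta=1$. By \cite[Sections 7 and 8]{Stu17}, $H>0$ for small $r$, and the frequency has a limit $\alpha>0$. Moreover, every blow-up sequence has a subsequence converging locally uniformly to an $\alpha$-homogeneous $\Dir$-minimizer with unit $L^2(B_1)$ norm. By Theorem \ref{t:almost} all these limits have the same normalized trace on $\Sf$, so they coincide.
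\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dir}]
The uniqueness in $(a)$ follows in the same way. For any $r_j\downarrow0$, the normalized maps $u(r_je^{-t}x)$ are minimizers for the metric $e^{-2t}(dt^2+g_\Sf)$, and they converge locally uniformly to $e^{-\alpha t}\varphi$. By Proposition \ref{p:scales} and Lemma \ref{l:chart}, $c_{r_j}=u[\xi_j]$ with $[\xi_j]\to0$. The singular points in this slice are exactly those of $\Phi_j(Z)$.

In $(b)$, the frequency increases to $\alpha$ as $r\to\infty$, and \eqref{e:claim} holds with no error term. So $D:=\alpha-I\geq0$ satisfies $-rD'\geq\sigma^2+C^{-1}D^p$ whenever $r$ is large and $c_r$ is close to $\varphi$. We conclude as in Theorem \ref{t:almost}.
\end{proof}

\section{Area minimizing currents: proof of Theorem \ref{t:cur}}\label{s:cur}

After restricting $T$ to a neighborhood of $0$, set $\mu(r):=\|T\|(B_r\times\R^k)-Q|B_r|=|B_r|E(r)$. We use the strong approximation theorem of \cite{Alm00,DLS14}. For some $\gamma_1>0$ and small $E:=E(4r)$, it provides $f_r\colon B_r\to\A_Q(\R^k)$ with $\mathrm{Lip}(f_r)\leq CE^{\gamma_1}$, whose graph coincides with $T$ over a closed set $K_r$. Moreover,
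\[
|B_r\setminus K_r|+\|T\|\big((B_r\setminus K_r)\times\R^k\big)+\sup_{r'\leq r}|\Dir(f_r,B_{r'})-2\mu(r')|\leq CE^{1+\gamma_1}r^m .
\]
We glue these maps into an almost minimizer. The exponent $\gamma_1$ may decrease from line to line.

\textit{Step 1: $f_r$ minimizes $\Dir$ in $B_{r/2}$ up to $CE^{1+\gamma_1}r^m$.} Scale so that $r=1$, and write $f=f_1$. Choose $R\in(\frac12,1)$ such that $\int_{\partial B_R}|Df|^2\leq CE$, and such that the slices of $T$ and of the graph of $f$ over $\partial B_R$ differ by mass at most $CE^{1+\gamma_1}$. Let $v$ be $\Dir$-minimizing in $B_R$ with trace $f$, and set $e(\eta):=\Dir(v,B_R\setminus B_{R-\eta})$.

Recall that two traces $c$, $c'$ can be joined across a layer of width $\eta$ with energy at most
\[
C\eta\int\big(|Dc|^2+|Dc'|^2\big)+\frac C\eta\int\G(c,c')^2 .
\]
For Lipschitz traces this can be done with Lipschitz constant $C(\mathrm{Lip}\,c+\mathrm{Lip}\,c'+\eta^{-1}\sup\G(c,c'))$; see \cite{DLS14} and \cite[Section 5]{Stu17}.

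Shrink $v|_{B_{R-\eta}}$ to $B_{R-n\eta}$, which does not increase its energy, and join it to $f|_{\partial B_R}$. Minimality gives $e\leq Cn\eta(E+e')+Ce/n$. Fixing $n$ large and integrating, we obtain $e(\eta)\leq CE\eta^b$ for some $b\in(0,1)$.

By higher integrability \cite{Spa10,DLS14}, $\|Dv\|_{L^s(B_{R-\eta})}\leq C\eta^{-C}E^{1/2}$ for some $s>2$. So the Lipschitz truncation $v'$ of $v$ in $B_{R-\eta}$ at level $E^{1/4}$ \cite{DLS11} satisfies
\[
\int_{\{v\neq v'\}}\big(|Dv'|^2+\G(v,v')^2\big)\leq C\eta^{-C}E^{1+(s-2)/4}.
\]
Take $\eta=E^a$, with $a>0$ so small that the right-hand side is at most $E\eta^3$. At a suitable radius in $(R-2\eta,R-\eta)$, join $v'$ to $f|_{\partial B_R}$. For small $a$, the resulting map has Lipschitz constant at most $CE^{\gamma_1}$ and energy at most $\Dir(v,B_R)+CE\eta^b$. Its graph, together with a filling of the difference between the two slices, is a competitor for $T$. The Taylor expansion of the area now gives $\Dir(f,B_R)\leq\Dir(v,B_R)+CE^{1+\gamma_1}$, as required.

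\textit{Step 2: gluing.} Let $\varrho_i:=2^{-i}$ and $E_i:=E(4\varrho_i)$. The maps $f_{\varrho_i}$ and $f_{\varrho_{i+1}}$ agree outside a set of measure $CE_i^{1+\gamma_1}\varrho_i^m$, on which they differ by at most $C\varrho_i$. By averaging, there is a layer of width $E_i^{\gamma_1/2}\varrho_i$ in $\{\varrho_i/8<|x|<\varrho_i/6\}$ on which both have energy at most $CE_i^{1+\gamma_1/2}\varrho_i^m$, and across which they can be joined with energy of the same order. This defines a map $u$ near $0$, equal to $f_{\varrho_i}$ between consecutive layers.

By the decay of $E$, the error at the $i$-th scale is at most $C\varrho_i^\beta\mu(4\varrho_i)$, for some $\beta>0$. Summing over the scales, we get
\begin{equation}\label{e:cur1}
|\Dir(u,B_r)-2\mu(r)|\leq Cr^\beta\mu(64r).
\end{equation}
Given $r$, choose $i$ with $\varrho_i/8<r\leq\varrho_i/4$. Then $u=f_{\varrho_i}$ on $\partial B_{\varrho_i/4}$, and the two maps have the same energy in $B_{\varrho_i/4}$ up to $Cr^\beta\mu(64r)$. Hence Step 1 gives
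\begin{equation}\label{e:cur2}
\Dir(u,B_r)\leq\Dir(v,B_r)+Cr^\beta\mu(64r)\qquad\text{whenever }v=u\text{ on }\partial B_r .
\end{equation}

\textit{Step 3: doubling.} Let $r_j\downarrow0$ be the radii which produce $\varphi$. On $B_{r_j/16}$, the maps $u$ and $f_{r_j}$ have energy at most $C\mu(4r_j)$, and they agree outside a set of relative measure $o(1)$. Their normalized rescalings therefore have the same limit, in $L^2$ and in the sense of traces on spheres. Set $\bar r:=r_j/16$. For large $j$, $I(\bar r)$ is bounded independently of $j$. Also, for every large constant $\Lambda_0$ independent of $j$, the inequality
\begin{equation}\label{e:cur3}
\mu(64r)\leq\Lambda_0\,H(r)/r
\end{equation}
holds on $[\bar r/64,\bar r]$, even with $\Lambda_0/2$ in place of $\Lambda_0$.

Suppose that \eqref{e:cur3} holds on $[r_*,\bar r]$. By \eqref{e:cur2}, so does \eqref{e:almost}, with $\Lambda=C\Lambda_0$. If $j$ is large, \eqref{e:mon} then bounds $I$ and $\int(\nu-I)^2\,dr/r$ on this interval, independently of $\Lambda_0$. Hence $H(64r)\leq CH(r)$ for $r_*\leq r\leq\bar r/64$. For these radii, \eqref{e:cur1} and \eqref{e:cur3} at $64r$ give
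\[
2\mu(64r)\leq\Dir(u,B_{64r})+C\Lambda_0r^{\beta-1}H(64r)\leq CH(r)/r,
\]
with $C$ independent of $\Lambda_0$. If $\Lambda_0$ is large, this improves \eqref{e:cur3} by a factor $2$. Since $\mu$ is monotone and $H$ is continuous, \eqref{e:cur3} holds for all $r\leq\bar r$.

Thus $u$ is an almost minimizer with $H>0$ and bounded frequency. By \eqref{e:mon}, $I$ has a limit at $0$, and $\nu-I\in L^2(dr/r)$. The limit is therefore the growth exponent of every blow-up, so it equals the degree $\alpha$ of $\varphi$. Theorem \ref{t:almost} now shows that $c_r$ converges to the normalized trace of $\varphi$.

Finally, $\mu(r)\approx H(r)/r$ by \eqref{e:cur1} and \eqref{e:cur3}, and $\mu$ is doubling. So $u$ and $f_r$ have the same normalized limits on all of $B_1$, and these limits are non-trivial. Each of them is a positive multiple of $\varphi$. \qed

\end{document}
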